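\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\av}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\title[Hyperbolic matrices in a common Veech group]{Prescribed hyperbolic matrices and real number fields arising in Veech groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Which Fuchsian groups occur in Veech groups is a basic open problem about translation surfaces. We solve it, up to powers of the generators, for groups generated by finitely many hyperbolic matrices. Such matrices have powers in one Veech group exactly when they have powers that are defined over a common real number field and dominate their Galois conjugates. It follows that finitely many bi-Perron units have powers occurring as stretch factors of independent pseudo-Anosov maps in one Teichm\"uller disc if and only if they have the same trace field. In particular, every real number field is the trace field of a non-elementary Veech group.
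\end{abstract}

\maketitle

\section{Introduction}

The \textit{Veech group} $\SL(X)$ of a closed translation surface $X$ is the group of derivatives of its orientation-preserving affine homeomorphisms. It is a discrete subgroup of $\SL_2(\R)$, and its hyperbolic elements are the derivatives of pseudo-Anosov maps. Fried \cite{Fri} showed that the stretch factor $\lambda$ of such a map is a \textit{bi-Perron unit}: its Galois conjugates other than $\lambda^{\pm1}$ lie in the annulus $\lambda^{-1}<|z|<\lambda$. We call $\Q(\lambda+\lambda^{-1})$ the \textit{trace field} of $\lambda$. Kenyon and Smillie \cite{KS} showed that all hyperbolic elements of a Veech group have the same trace field.

Fried asked whether every bi-Perron unit has a power that is a stretch factor. Pankau \cite{Pan} proved this for Salem numbers using Thurston's construction \cite{Thu}, and he realized every totally real field as a trace field. Liechti and Pankau \cite{LP} treated units whose conjugates are real or unimodular, and Kenyon \cite{Ken} built pseudo-Anosov maps from toral automorphisms. Fried's question is the cyclic case of a larger problem, posed in \cite{HMSZ}: which Fuchsian groups arise in Veech groups?

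Beyond the cyclic case the problem is much more rigid, since two maps must be affine for the same flat structure. The constructions of Thurston and Veech \cite{Thu,Vee}, and the infinitely generated groups of \cite{McM2,HS}, all rely on parabolic elements. Hubert and Lanneau \cite{HL} proved that a Veech group with both parabolic and hyperbolic elements has a totally real trace field. Hubert, Lanneau and M\"oller \cite{HLM} found a non-elementary Veech group without parabolic elements by an explicit computation on the genus three Arnoux--Yoccoz surface. We know of no earlier general construction of such groups.

Let $K\subset\R$ be a number field. Call $A\in\SL_2(\OK)$ \textit{dominant over $K$} if $\tr A>2$ and, for every embedding $\sigma\colon K\to\C$ other than the inclusion, $\sigma(A)$ has smaller spectral radius than $A$. Equivalently, the larger eigenvalue of $A$ is a bi-Perron unit with trace field $K$.

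\vspace{1em}
\textbf{Theorem A.} \textit{Let $A_1,\dots,A_k\in\SL_2(\R)$ be hyperbolic matrices, no two with a common eigenline. Some Veech group contains a positive power of every $A_m$ if and only if the $A_m$ have positive powers that are simultaneously conjugate to dominant matrices over one real number field.}

\textit{If the $A_m$ are themselves dominant over $K$, then for every sufficiently large $n$ there is a translation surface $X$ with $A_1^n,\dots,A_k^n\in\SL(X)$.}

\vspace{1em}
The case $k=1$ is the statement Fried asked about. Our concern is $k\ge2$, where the theorem prescribes the matrices themselves, and hence the relative position of all their axes. Powers cannot be avoided, because the $A_m$ need not generate a discrete group. We draw two consequences.

\vspace{1em}
\textbf{Theorem B.} \textit{Bi-Perron units $\lambda_1,\dots,\lambda_k$ have powers that are the larger eigenvalues of free generators of a rank $k$ subgroup of a Veech group if and only if they have the same trace field. Every real number field is the trace field of a non-elementary Veech group.}

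\vspace{1em}
\textbf{Theorem C.} \textit{Given a finite set of at least four directions in $\R^2$, there is a translation surface on which each of them is the expanding direction of an affine pseudo-Anosov map if and only if their cross-ratios are algebraic.}

\vspace{1em}
As in \cite{Pan}, we prescribe algebraic data first and then solve for the intersection matrix of two multicurves. As in Penner's construction \cite{Pen}, we twist different curves by different amounts. The individual multitwists are then not affine, which is how we avoid the restriction to totally real fields. The method gives no useful bound on the genus, and it does not determine the whole Veech group.

Section 2 reduces Theorem A to linear equations for an integer matrix. Section 3 shows that a suitable real solution is enough. In Section 4 we choose the parameters. Sections 5 and 6 solve the equations at the inclusion $K\subset\R$ and at the other embeddings. The three theorems are proved in Section 7.

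\section{Thurston's Construction with Parallelograms}

Let $Q$ be a nonnegative integer matrix with rows indexed by $I$ and columns by $J$, whose bipartite graph is connected. Take $Q_{ij}$ squares labelled $(i,j)$. Glue the squares with first label $i$ into one horizontal annulus, and those with second label $j$ into one vertical annulus. The cores of these annuli form two multicurves on a closed surface, with intersection matrix $Q$.

For a function $x'$ on $J$ we write $Qx'$ for the usual product. For a function $x$ on $I$ we write $Qx$ for $Q^Tx$. The domain of the function always decides which is meant.

\begin{definition}
A \textit{configuration} is a pair of functions $x\colon I\to\R^2$ and $x'\colon J\to\R^2$ with $\det(x(i),x'(j))>0$ for all $i,j$. The translation surface $X(x,x')$ is obtained by replacing each square labelled $(i,j)$ with a parallelogram, its vertical sides becoming $x(i)$ and its horizontal sides $x'(j)$.
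\end{definition}

Clearly $X(Bx,Bx')=B\cdot X(x,x')$ for $B\in\SL_2(\R)$. The next lemma is in the spirit of the staircase moves of \cite{DU}.

\begin{lem}\label{move}
Let $N\colon I\to\Z$. If $(x,x')$ and $(x+NQx',x')$ are both configurations, then they define isomorphic translation surfaces. The same holds for $(x,x')$ and $(x,x'+NQx)$ when $N\colon J\to\Z$.
\end{lem}

\begin{proof}
Develop the annulus of row $i$ into the plane. One boundary is a polygonal line $\gamma$ with sides $x'(j)$, invariant under translation by $c=(Qx')(i)$. Since every $\det(x(i),x'(j))$ is positive, the annulus is the region between $\gamma$ and $\gamma+x(i)$, modulo $c$. Replacing $x(i)$ with $x(i)+N(i)c$ changes neither this region nor the labels of the boundary segments modulo $c$. So the annuli and their gluings are the same. Columns are treated in the same way.
\end{proof}

Until the end of Section 6 we assume that $A_1,\dots,A_k$ are dominant over $K$ and have $2k$ distinct eigenlines. Put $B_m=A_m^n$. Label the expanding and contracting eigenlines of $A_m$ by $m^+$ and $m^-$. Let $\EE$ be the set of these labels, and let $e\mapsto\bar e$ exchange $m^+$ and $m^-$.

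We look for vector-valued functions $w,x_1^e,x_3^e,x_5^e$ on $I$ and $x_0,x_2^e,x_4^e,x_6^e$ on $J$, for $e\in\EE$. Writing $x_0^e=x_0$, they should satisfy
\begin{align}
x_1^e&=w+N_1^e\,Qx_0,\label{e1}\\
x_t^e&=x_{t-2}^e+N_t^e\,Qx_{t-1}^e\qquad(2\le t\le6),\label{e2}\\
B_mx_6^{m^-}&=x_6^{m^+},\qquad B_mx_5^{m^-}=x_5^{m^+}+N_7^m\,Qx_6^{m^+},\label{e3}\\
\det\bigl(&x_t^e(i),x_{t\pm1}^e(j)\bigr)>0\qquad(t=1,3,5,\ \text{all }i,j).\label{e4}
\end{align}
The \textit{twisting numbers} $N_t$ are integer-valued functions, on $I$ for odd $t$ and on $J$ for even $t$.

\begin{prop}\label{reduce}
If \eqref{e1}--\eqref{e4} hold in $\R^2$, then $B_1,\dots,B_k$ lie in one Veech group.
\end{prop}

\begin{proof}
By \eqref{e1} and Lemma \ref{move}, the surface $X=X(x_1^e,x_0)$ does not depend on $e$. By \eqref{e2} it is isomorphic to $X(x_5^e,x_6^e)$ for every $e$. By \eqref{e3}, the surfaces $B_m\cdot X(x_5^{m^-},x_6^{m^-})$ and $X(x_5^{m^+},x_6^{m^+})$ are isomorphic. Hence $B_m\cdot X\cong X$.
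\end{proof}

\section{Constructing Integer Matrices from Real Solutions}

We will solve the equations with values in $\OK^2$. Collect the unknowns of a row and of a column into
\[
\phi=(x_1^e,x_3^e,x_5^e)\in\LL=\OK^{12k},\qquad
\phi'=(x_0,x_2^e,x_4^e,x_6^{m^+})\in\LL'=\OK^{10k+2}.
\]
We regard $x_6^{m^-}$ as an abbreviation for $B_m^{-1}x_6^{m^+}$. Put $E=\LL\otimes_\Z\R$ and $E'=\LL'\otimes_\Z\R$.

Each row and each column will belong to one of finitely many \textit{classes}, and the class determines its twisting numbers. We will have $N_t\ne0$ for $t\ge2$, and in each class the $N_1^e$ will not all be equal.

For a row class $a$, let $E_a\subset E$ be the subspace on which $x_1^e=w+N_1^ey$ for some $w$ and $y$. Solving \eqref{e1}--\eqref{e3} for $Q\phi'$ gives a linear map $L_a\colon E_a\to E'$,
\[
L_a\phi=\Bigl(y,\ \frac{x_3^e-x_1^e}{N_3^e},\ \frac{x_5^e-x_3^e}{N_5^e},\ \frac{B_mx_5^{m^-}-x_5^{m^+}}{N_7^m}\Bigr).
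\]
For a column class $a$ put $E_a=E'$, and let $L_a\phi'\in E$ have entries $(x_t^e-x_{t-2}^e)/N_t^e$ for $t=2,4,6$. The equations now read
\begin{equation}\label{lin}
Q\phi'=L\phi,\qquad Q\phi=L\phi',
\end{equation}
where $L$ means $L_a$ on the class $a$, and the vector of a row or column of class $a$ must lie in $E_a$. Let $\LL_a$ be the lattice of integral vectors of $E_a$ whose image under $L_a$ is integral.

\begin{definition}
A \textit{real solution} consists of finite sets $I,J$ of \textit{types} and a real kernel $Q(i,j)$. Each type has a class $a$, a weight $\mu>0$ and a vector $\phi$ or $\phi'$ in $E_a$. We require \eqref{lin}, where now
\[
(Q\phi')(i)=\sum_jQ(i,j)\mu_j\phi'_j,\qquad (Q\phi)(j)=\sum_iQ(i,j)\mu_i\phi_i.
\]
The \textit{moment} of a row class is $\Gamma_a=\sum_{i\in a}\mu_i\phi_i\phi_i^T$, and likewise for a column class. The solution is \textit{rich} if in every class the tensors $\phi_i\phi_i^T$, or $\phi'_j\phi_j'^T$, span $\Sym^2E_a$.
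\end{definition}

\begin{lem}\label{kernel}
Suppose that $\Gamma=\sum\mu_i\phi_i\phi_i^T$ and $\Gamma'=\sum\mu_j\phi'_j\phi_j'^T$ are invertible. Given $\psi\colon I\to E'$ and $\psi'\colon J\to E$, there is a kernel with $Q\phi'=\psi$ and $Q\phi=\psi'$ if and only if
\begin{equation}\label{compat}
\sum\mu_i\phi_i\psi_i^T=\sum\mu_j\psi'_j\phi_j'^T.
\end{equation}
If $F$ denotes this common value, one such kernel is
\begin{equation}\label{formula}
\psi_i^T\Gamma'^{-1}\phi'_j+\phi_i^T\Gamma^{-1}\psi'_j-\phi_i^T\Gamma^{-1}F\,\Gamma'^{-1}\phi'_j.
\end{equation}
If $\|\ell\psi\|_2\le c\|\ell\phi'\|_2$ and $\|\ell\psi'\|_2\le c\|\ell\phi\|_2$ for all linear functionals $\ell$, this kernel has operator norm at most $3c$.
\end{lem}

\begin{proof}
If a kernel exists, both sides of \eqref{compat} equal $\sum\mu_i\mu_jQ(i,j)\phi_i\phi_j'^T$. The converse follows by substituting \eqref{formula}. The first term of \eqref{formula} is the orthogonal projection onto the span of the coordinates of $\phi'$, followed by the map $\ell\phi'\mapsto\ell\psi$, so it has norm at most $c$. The second term is symmetric to the first. The third is the first composed with a projection.
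\end{proof}

When $\psi=L\phi$ and $\psi'=L\phi'$, condition \eqref{compat} depends only on the moments $\Gamma_a$.

The data will depend on a parameter $G\to\infty$. We call a quantity \textit{polynomial} if it is at most $G^C$, with $C$ independent of $G$. The next result plays the role that the cone argument plays in Lind's theorem \cite{Lin}.

\begin{prop}\label{round}
Suppose that the following hold for all large $G$.
\begin{enumerate}
\item[(a)] The number of classes is bounded. The twisting numbers and the entries of all $\sigma(B_m)$ are polynomial.
\item[(b)] The lattices $\LL_a$ generate $\LL$ as $a$ runs over the row classes, and generate $\LL'$ as $a$ runs over the column classes.
\item[(c)] There is a rich real solution with a bounded number of types, with weights in a fixed interval $[c,1]$ where $c>0$, and with $Q(i,j)\ge G/2$. It satisfies \eqref{e4} at the inclusion $K\subset\R$.
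\end{enumerate}
Then for large $G$ there is a nonnegative integer matrix $Q$ for which \eqref{e1}--\eqref{e4} have a solution in $\OK^2$.
\end{prop}

\begin{proof}
\textit{Step} 1: \textit{polynomial bounds.} Consider a bounded number of polynomial equations and inequalities, of bounded degree, in a bounded number of variables, with integer coefficients of size at most $H$, where $H\ge2$. If they have a real solution, they have one of size at most $H^C$ \cite{BR}. Condition (c) is such a system; the fixed algebraic numbers that describe $K\subset\R$ can be encoded by one more variable.

Add variables for $\Gamma^{-1}$, for $\Gamma'^{-1}$, and for the inverses of the determinants in \eqref{e4}. Add variables for a right inverse of each surjection $(m_i)\mapsto\sum_{i\in a}m_i\mu_i\phi_i\phi_i^T\in\Sym^2E_a$. We may then assume that the solution and all these inverses are polynomial.

By Cramer's rule each $\LL_a$ has a polynomial basis. By (b), each vector in a fixed basis of $\LL$ or $\LL'$ is an integer combination of these basis vectors with polynomial coefficients. Below, $C$ does not depend on the number $R$ that we now introduce.

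\textit{Step} 2: \textit{integral types.} Let $R$ be a large fixed power of $G$, and choose $h=O(\log G)$ with $2^h\ge R^2$. For a type $i$ of class $a$, choose $b_i\in\LL_a$ within $G^C$ of $R\phi_i$. Let $\mathcal B_i$ consist of $b_i$ and the basis of $\LL_a$. Replace $i$ by $T_i=O(\log G)$ new types of class $a$, with vectors
\[
2^hb_i\qquad\text{and}\qquad 2^hb_i+2^lb\quad(b\in\mathcal B_i,\ 0\le l\le h).
\]
After division by $2^hR$, each of these is $t\phi_i+O(G^C/R)$ for some $t\in[1,2]$. Give it the weight $\mu_i/(T_it^2)$. Do the same for the columns.

The rescaled moments are within $O(G^C/R)$ of the old ones. By richness we can restore them exactly, multiplying the weights that come from each old type by $1+O(G^C/R)$. So \eqref{compat} still holds. The kernel $tt'Q(i,j)$ solves the rescaled equations up to errors $O(G^C/R)$. These errors satisfy \eqref{compat}, so \eqref{formula} removes them with a correction of size $O(G^C/R)$.

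If $R$ is large enough, we obtain a real solution that satisfies \eqref{e4} and has kernel at least $G/4$. It has $T=O(\log G)$ types, with vectors in the lattices $\LL_a$, and its weights are at least a constant times $1/T$.

\textit{Step} 3: \textit{integral rows.} Fix a row type, and let $\psi\in\LL'$ be the image of its vector under $L$. We claim that every real vector $r$ with $\sum_jr_j\phi'_j=\psi$ is within $O(T^2)$ of an integer vector with the same property.

Round $r$ down. The error $z\in\LL'$ is a real combination of the vectors $b\in\mathcal B_j$, with coefficients $O(2^hT)$. Rounding these coefficients down leaves a vector of $\LL'$ of size at most $RG^C$. That vector is an integer combination of the bases of the $\LL_a$, with coefficients at most $RG^C\le2^h$. Thus $z=\sum m_bb$ with integers $m_b=O(2^hT)$. Each $2^lb$ with $l\le h$ is a difference of the vectors of two types. Expanding the $m_b$ in binary therefore writes $z$ as an integer combination of the $\phi'_j$ with coefficients $O(T)$. This proves the claim.

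It follows that every real solution $r$ lies in the convex hull of the integer solutions within $O(T^2)$ of it. Otherwise a hyperplane would separate $r$ from those solutions, and the claim would fail at a point pushed away from the hyperplane on the side of $r$.

Apply this to $r_j=Q(i,j)\mu_j$, whose entries are at least a constant times $G/T$. For large $G$ it is an average, with positive probabilities $\pi_{i,r}$, of positive integer vectors $r$ with $\sum_j r_j\phi'_j=L\phi_i$. In the same way we get probabilities $\pi_{j,r'}$ for each column type.

\textit{Step} 4: \textit{the matrix.} The numbers $\omega_{i,r}=\mu_i\pi_{i,r}$ and $\omega_{j,r'}=\mu_j\pi_{j,r'}$ satisfy
\[
\sum_r\omega_{i,r}\,r_j=\sum_{r'}\omega_{j,r'}\,r'_i\qquad\text{for all }i,j,
\]
since both sides equal $\mu_i\mu_jQ(i,j)$. This homogeneous integer system has a positive real solution, so it has a positive integer solution, which we again call $\omega$.

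Take $\omega_{i,r}$ vertices of type $i$, each with $r_j$ half-edges directed to type $j$. Do the same for the column types. For each pair $(i,j)$ the two numbers of half-edges agree, so we can match them. Any connected component of the resulting bipartite graph gives the required matrix.
\end{proof}

\section{Choosing the Parameters}

There are three main parameters, chosen in this order: a large $M$ depending only on $k$, a small $\delta>0$, and $G\to\infty$. Constants in $O(\delta)$ and $O(\delta^2)$ may depend on $M$, but not on $\delta$ or $G$. The symbol $o(1)$ refers to $G\to\infty$ with $M$ and $\delta$ fixed.

The eigenlines have real algebraic slopes $z_e$. After conjugating by an element of $\SL_2(\Z)$ we may assume that these are finite. Choose a real algebraic number $z$ of degree greater than $2k$ over the field they generate. Put
\[
u=(0,-1),\qquad v=(1,z),\qquad \theta_e=\frac1{z-z_e},\qquad u_e=u+\theta_ev.
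\]
Then $\det(u,v)=1$, and $u_e$ spans the eigenline $e$. The $\theta_e$ are linearly independent over $\Q$, since a relation would give a nonzero polynomial of degree less than $2k$ vanishing at $z$.

\begin{lem}\label{kron}
There is a polynomial $H$ such that, for large $G$, the convex body
\[
\mathcal C=\{\tau\theta+y:\ |\tau|\le H,\ \|y\|_\infty\le G^{-8}\}\subset\R^{\EE}
\]
contains a basis of $\Z^\EE$, and every translate of $\mathcal C$ meets $\Z^\EE$.
\end{lem}

\begin{proof}
Liouville's inequality gives $|m\cdot\theta|\ge c\|m\|_1^{-D}$ for nonzero $m\in\Z^\EE$. If $H$ is a large power of $G$, it follows that $H|m\cdot\theta|+G^{-8}\|m\|_1\ge G$. So the first minimum of the polar body of $\mathcal C$ is at least $G$. By Mahler's transference theorem, all successive minima of $\mathcal C$ are $O(1/G)$. Both assertions follow; see \cite[Chapters V, VIII and XI]{Cas}.
\end{proof}

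A \textit{sign} is a uniform random variable with values $\pm1$. Let $\Omega$ and $\Omega'$ be the finite probability spaces with the following independent coordinates:
\[
\Omega:\ \ \xi_3^e,\ \xi_5^e,\ \xi_7^m,\ \eta_4^e,\ \eta_6^e,\ \zeta,\ \iota;\qquad\quad
\Omega':\ \ \xi_4^e,\ \xi_6^e,\ \eta_3^e,\ \eta_5^e,\ \eta_7^m,\ \zeta'.
\]
All of them are signs, except $\iota$, which is uniform in $\{0,\dots,2k\}$. Rows will live over $\Omega$ and columns over $\Omega'$. We omit superscripts when no confusion can arise, and in the index $7$ we read $m^\pm$ as $m$. Put
\[
\nu_t=1+\gamma_t\xi_t,\qquad\gamma_3=\gamma_4=\gamma_7=\tfrac12,\qquad\gamma_5=\gamma_6=\frac{M^2-1}{M^2+1}.
\]

Write $N_t=G_tn_t$ for $t\ge2$, where
\[
G_2=G_3=G_4=G,\qquad G_5=-G_6=\tfrac12(M+M^{-1})G.
\]
Set $s_t=GG_t$ and $D_e=\theta_e-\theta_{\bar e}$. Define the scales
\[
P_1=GH,\quad P_t=s_tP_{t-1}\ \ (2\le t\le6),\qquad Z_0^e=-\frac1{GD_e},\quad Z_t^e=-\frac{Z_{t-1}^e}{s_{t+1}}\ \ (1\le t\le6).
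\]
The last of these involves a number $s_7=s_7^e$, which we choose so that
\begin{equation}\label{junction}
Z_6^e=\lambda_m^{-n}P_6\qquad(e=m^\pm),
\end{equation}
where $\lambda_m$ is the larger eigenvalue of $A_m$. Then $s_7^{m^-}=-s_7^{m^+}$. Put $G_7^m=s_7^{m^+}/G$.

We have $\lambda_m^nG^{-C}\le|G_7^m|\le\lambda_m^n$, with $C$ independent of $n$. By dominance there is $\alpha<1$ with $\|\sigma(B_m)\|\le\lambda_m^{\alpha n}$ for large $n$ and every $\sigma$ other than the inclusion. Given a large $n$, let $G=\lfloor e^{n/C_0}\rfloor$ for a sufficiently large constant $C_0$. Then for these $\sigma$,
\begin{equation}\label{dom}
G\,\|\sigma(B_m)\|\big/|G_7^m|\longrightarrow0.
\end{equation}
In particular $|G_7^m|\to\infty$. The number $G_7^m$ and the entries of all conjugates of $B_m$ are polynomial.

By the prime number theorem we can choose $N_2^e,N_5^e,N_6^e,N_7^m$ so that each takes two distinct prime values, up to sign, and
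\[
n_2=(1+\delta\gamma_3\eta_3)^{-1}+o(1),\qquad n_t=\nu_t+o(1)\quad(t=5,6,7).
\]
Each of them depends only on the sign that appears in its formula. In particular, $G/|N_5|$ and $G/|N_6|$ take the values $M+o(1)$ and $M^{-1}+o(1)$. Put
\[
g_e=\frac{1-G^{-4}\nu_4^e}{n_2^e},\qquad c_e=\av g_e=1+o(1).
\]

By Lemma \ref{kron}, there are an integer vector $(N_1^e)_e$ and a real number $\tau$, both functions of $((\xi_3^e)_e,\iota)$, such that
\begin{equation}\label{fork}
N_1^e-\tau\theta_e=-c_e\nu_3^e\,G^{-3}+O(G^{-8}),\qquad \tau=P_1+O(H),
\end{equation}
and such that the values of $(N_1^e)_e$ generate $\Z^\EE$. Indeed, the covering property gives the value for $\iota=0$, and for $\iota\ge1$ we add the basis vectors contained in $\mathcal C$. The numbers $N_3$ and $N_4$ are chosen in the next section.

\section{Solving the Equations at the Inclusion}

The space $E$ is the direct sum of its components at the infinite places of $K$, and the maps $L_a$ respect this decomposition. So it makes sense to speak of a real solution at one place. The row classes will be the points of $\Omega\times\{\pm\}^\EE$, and the column classes the points of $\Omega'\times\{\pm\}^\EE$.

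\begin{prop}\label{identity}
For small $\delta$ and large $G$ we can choose $N_3$ and $N_4$ with the following properties.
\begin{enumerate}
\item[(i)] $N_3^e$ depends only on $\xi_3^e$, $\eta_4^e$ and the $e$th extra sign. $N_4^e$ depends only on $\xi_4^e$, $\eta_5^e$ and the $e$th extra sign. The two values of the extra sign give distinct primes, and $n_t=\nu_t+O(\delta)$ for $t=3,4$.
\item[(ii)] At the inclusion $K\subset\R$ there is a rich real solution that satisfies \eqref{e4} and has kernel $G(1+O(\delta))$. Its weights are bounded below and sum to $1$ on each side, and it has a bounded number of types.
\end{enumerate}
\end{prop}

\begin{proof}
At first we allow $N_3$ and $N_4$ to be real-valued.

\textit{Step} 1: \textit{the first two twists.} Write $f\otimes f'$ for the kernel $f(i)f'(j)$. On $\Omega\times\Omega'$ let $Q=GQ_0$, where
\[
Q_0=1+\delta\,\zeta\otimes\zeta'+\sum_e\xi_3^e\otimes2\Bigl(\frac{g_e}{c_e}-1\Bigr)+\delta\sum_{t=5,7}\xi_t\otimes\eta_t+\delta\sum_{t=4,6}\eta_t\otimes\xi_t.
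\]
The last two sums also run over the superscripts. Then
\begin{equation}\label{Qzero}
Q_01=1,\qquad Q_0(c_e\nu_3^e)=g_e,\qquad Q_0\xi_t=\delta\eta_t+o(1)\quad(3\le t\le7).
\end{equation}
Put $w=\tau u$ and $x_0=G^{-1}v+\varepsilon\zeta'u$. Here $\varepsilon>0$ is chosen after $G$, so small that it affects none of the estimates below. Equations \eqref{e1} and \eqref{e2} now determine $x_1^e$ and $x_2^e$. In particular,
\begin{equation}\label{xone}
x_1^e=(\tau+\varepsilon\delta G\zeta N_1^e)\,u+N_1^e\,v.
\end{equation}

Introduce scalar functions by
\[
x_t^e=P_t\,p_t^e\,u_e+Z_t^e\,q_t^e\,u_{\bar e}\qquad(1\le t\le6).
\]
Since $v=(u_e-u_{\bar e})/D_e$, the $u_{\bar e}$-coordinate of $x_0$ is $Z_0^e$, up to the $\varepsilon$-term. By \eqref{fork} we have $p_1=1+o(1)$ and $q_1=c_e\nu_3+O(G^{-5})$. The equation for $x_2$, together with \eqref{Qzero}, gives
\[
p_2=n_2+o(1),\qquad q_2=G^4(1-n_2Q_0q_1)+o(1)=\nu_4+o(1).
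\]

\textit{Step} 2: \textit{closing up.} By \eqref{junction}, the remaining equations are
\begin{align}
p_t&=n_tQ_0p_{t-1}+\frac{p_{t-2}}{s_{t-1}s_t},&
q_{t-2}&=n_tQ_0q_{t-1}+\frac{q_t}{s_ts_{t+1}}\quad(3\le t\le6),\label{pq}\\
q_6^e&=\kappa_e\,p_6^{\bar e},&
q_5^e&=n_7Q_0q_6^e-\frac{\kappa_e\,p_5^{\bar e}}{s_6s_7^e},\label{pq7}
\end{align}
with all $\kappa_e=1$. We keep $\kappa_{m^-}=1$, but treat $\kappa_{m^+}$ as an unknown. This amounts to multiplying the smaller eigenvalue of $B_m$ by $\kappa_{m^+}$. To compensate we add the equation $\av n_4^{m^+}=\av n_4^{m^-}$. We now have a square system in the unknowns $\kappa_{m^+}$, $n_3$, $n_4$, and $p_t,q_t$ for $3\le t\le6$.

In the limit $\delta=0$, $G=\infty$, the operator $Q_0$ is $\av$ and the fractions vanish. The system then has the solution
\[
\kappa_e=1,\qquad n_3=\nu_3,\qquad n_4=\nu_4,\qquad p_t=\nu_t,\qquad q_{t-2}=\nu_t,\qquad q_6^e=\nu_6^{\bar e}.
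\]
We check that the linearization there is injective, using dots for variations. The equation for $q_1$ gives $\dot n_3=0$. Let $a_e=\av\dot n_4^e$. The equations for the $p_t$ give $\av\dot p_6^e=a_e$. Those for the $q_t$ give
\[
\dot n_4^e=-\nu_4^e\,\av\dot q_3^e,\qquad \av\dot q_3^e=\av\dot q_6^e=a_{\bar e}+\dot\kappa_e.
\]
Taking $e=m^-$ gives $a_{m^-}=-a_{m^+}$, while the added equation gives $a_{m^-}=a_{m^+}$. So both vanish. Then $\dot\kappa_{m^+}=0$ and $\dot n_4=0$, and all other variations vanish in turn.

By the implicit function theorem, the system has a solution within $O(\delta)+o(1)$ of the limiting one. The same computation applies on the larger spaces of Step 4, which have a fixed size.

All $p_t$ and $q_t$ are positive and bounded below. For $t\ge2$,
\[
\det\bigl(x_t(i),x_{t-1}(j)\bigr)=-D_eP_tZ_{t-1}\Bigl(p_t(i)q_{t-1}(j)+\frac{q_t(i)p_{t-1}(j)}{s_ts_{t+1}}\Bigr),
\]
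where $i$ and $j$ lie on the appropriate sides. We have $P_tZ_{t-1}=-P_{t-1}Z_{t-2}$ and $-D_eP_1Z_0>0$. Also $\det(x_1,x_0)$ is close to $\tau/G$. So \eqref{e4} holds.

Finally, the area $\sum\mu_i\mu_jQ(i,j)\det(x(i),x'(j))$ is unchanged by the substitutions in Lemma \ref{move}, even for real $N$. Hence $(x_5^{m^+},x_6^{m^+})$ and $(x_5^{m^-},x_6^{m^-})$ have the same positive area. By \eqref{e3}, the modified matrix $B_m$ has determinant $1$. Therefore $\kappa_{m^+}=1$.

\textit{Step} 3: \textit{independence of the coordinates.} Write $\approx$ for equality up to $O(\delta^2)+o(1)$. Let $c$ denote various constants of size $O(\delta)$. Subtracting equations in \eqref{pq} and \eqref{pq7}, and using \eqref{Qzero}, we find
\begin{align*}
p_3-q_1&\approx\nu_3(c-\delta\gamma_4\eta_4),&
p_2-1&\approx-\delta\gamma_3\eta_3,\\
p_5-q_3&\approx\nu_5(c+\delta\gamma_4\eta_4-\delta\gamma_6\eta_6),&
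p_4-q_2&\approx\nu_4(c+\delta\gamma_3\eta_3-\delta\gamma_5\eta_5),\\
q_5^{m^+}-q_5^{m^-}&\approx\nu_7(c+\delta\gamma_6\eta_6^{m^-}-\delta\gamma_6\eta_6^{m^+}),&
p_6-q_4&\approx\nu_6(c+\delta\gamma_5\eta_5-\delta\gamma_7\eta_7).
\end{align*}
We also find
\begin{equation}\label{n34}
n_3\approx\nu_3(1-\delta\gamma_4\eta_4),\qquad n_4\approx\nu_4(1+c-\delta\gamma_5\eta_5).
\end{equation}

Let $\mathcal H$ be the space of functions of $((\xi_3^e)_e,\iota,\zeta)$. By \eqref{xone}, the coordinates of the $x_1^e$ lie in $\mathcal H$. They are linearly independent, because the functions $N_1^e$ are.

Modulo $\mathcal H$, the other coordinates of $\phi$ span the same space as $q_3^e$, $q_5^{m^+}$, and $\delta^{-1}$ times the three differences on the left. Up to $O(\delta)+o(1)$, these contain in turn the monomials
\[
\xi_5^e,\qquad\xi_7^m,\qquad\xi_3^e\eta_4^e,\qquad\xi_5^e\eta_6^e,\qquad\xi_7^m\eta_6^{m^+}.
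\]
Each monomial has a coefficient bounded away from zero, and occurs in no earlier function.

The coordinates of $\phi'$ span the same space as $1$, $\zeta'$, $q_2^e$, $q_4^e$, and $\delta^{-1}$ times the three differences on the right. The corresponding monomials are $1$, $\zeta'$, $\xi_4^e$, $\xi_6^e$, $\eta_3^e$, $\xi_4^e\eta_5^e$ and $\xi_6^e\eta_7^m$.

So the coordinates of $\phi$ are linearly independent, and so are those of $\phi'$. Moreover, each of $p_2^e,q_2^e,p_3^e,q_3^e$ has a \textit{dual function} of size $O(1/\delta)$. By this we mean a function that pairs to $1$ with it and to $0$ with the other coordinates on its side.

\textit{Step} 4: \textit{richness.} Now fix $\delta$ and $G$. For a type $i$, complete $\phi_i$ to a basis $\phi_i,b_1(i),\dots,b_d(i)$ of the component of $E_a$ at the inclusion. This subspace depends only on $N_1$. Replace $i$ by equally weighted copies indexed by $y\in\{-1,0,1\}^d$. Give them the same twisting numbers as $i$, and the vectors
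\[
\phi_i+\varepsilon_1\sum_ly_lb_l(i).
\]
Do the same for the columns.

This changes $L\phi$ and $L\phi'$ by terms of size $O(\varepsilon_1)$, which have mean zero over the copies of each type. Add to $Q$ the products of these terms with the dual functions of the old coordinates, which exist by Step 3. Then \eqref{lin} holds up to $O(\varepsilon_1^2)$.

Use this kernel and the perturbed $w$ and $x_0$ as data in Step 2. The implicit function theorem gives an exact solution within $O(\varepsilon_1^2)$ of the approximate one. In the basis $\phi_i,\varepsilon_1b_l(i)$, the copies of $i$ have coordinates $(1,y)+O(\varepsilon_1)$. No nonzero polynomial of degree at most two vanishes on $\{-1,0,1\}^d$. So for small $\varepsilon_1$ their tensor squares span the symmetric square. All the earlier estimates persist.

\textit{Step} 5: \textit{integral twisting numbers.} By \eqref{n34} we can choose pairs of primes $N_t^{e,\pm}$, for $t=3,4$, that depend only on the signs listed in (i) and satisfy
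\[
G/N_t^{e,\pm}=1/n_t^e\pm C'\delta^2+O(\delta^2)+o(1).
\]
Here $C'$ is a large constant, and the implied constant does not depend on $C'$.

Replace each type by copies with the same vector, choosing one of the two primes for each $e$ independently. Choose the probabilities so that the mean of $1/N_t^e$ is its previous real value. They lie in $[\frac14,\frac34]$.

The required values of $Q_0p_2,Q_0q_2,Q_0p_3,Q_0q_3$ change by $O(\delta^2)$, and the changes have mean zero over the copies of each type. Add to $Q_0$ their products with the dual functions from Step 3. This restores \eqref{lin} exactly, and changes $Q_0$ by $O(\delta)$.
\end{proof}

\begin{lem}\label{lattice}
These classes satisfy condition \textup{(b)} of Proposition \ref{round}.
\end{lem}

\begin{proof}
Fix a prime $p$ and a value of $((\xi_3^e)_e,\iota)$. We can choose the other coordinates of a row class $a$ so that no $N_3^e$, $N_5^e$ or $N_7^m$ is divisible by $p$. After localizing at $p$, the lattice $\LL_a$ then contains every integral $\phi$ with $x_1^e=w+N_1^ey$ for integral $w$ and $y$. The vectors $(N_1^e)_e$ generate $\Z^\EE$, so the sum of the $\LL_a$ has finite index prime to $p$ in $\LL$.

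For columns, choose a class in which no $N_2^e$, $N_4^e$ or $N_6^e$ is divisible by $p$. Its lattice already has index prime to $p$ in $\LL'$.
\end{proof}

\section{Solving the Equations at the Other Embeddings}

Fix an embedding $\sigma$ other than the inclusion. In this section $B_m$ means $\sigma(B_m)$, and the scalars are real or complex according to $\sigma$. The kernel need not be positive here, but it must be small. Moments and condition \eqref{compat} are understood in the Hermitian sense.

\begin{prop}\label{other}
If $M$ is large in terms of $k$, then for small $\delta$ and large $G$ there are moments $\Gamma_a$ at $\sigma$, positive definite on each $E_a$, that satisfy \eqref{compat} for $\psi=L\phi$ and $\psi'=L\phi'$. They satisfy the bounds in Lemma \ref{kernel} with $c=O(1/G)$.
\end{prop}

\begin{proof}
Forget the signs $\xi_5^e$ and $\xi_6^e$, and call what remains of a class a \textit{block}. All twisting numbers other than $N_5$ and $N_6$ are functions of the block. Give the blocks the uniform measure. We will enlarge both probability spaces by further independent signs. In Steps 1--3 all constants depend only on $k$.

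\textit{Step} 1: \textit{the first four twists.} We begin with a scalar solution of the equations for $x_1,\dots,x_4$. Take a new sign $\omega$ on the row side, and new signs $\omega_0',\omega',\omega_e'$ on the column side. Put
\[
w=\omega,\qquad x_0=\omega_0',\qquad \hat Q=G^{-1}\Bigl(\omega\otimes\omega'+\sum_e\xi_3^e\omega\otimes\omega_e'\Bigr).
\]
The equations, with $\hat Q$ in place of $Q$, give
\[
x_1^e=\omega,\quad x_2^e=\omega_0'+n_2^e\omega',\quad x_3^e=(1+n_3^e\av n_2^e)\,\omega,\quad x_4^e=x_2^e+n_4^e(a_e\omega'+b_e\omega_e').
\]
Here $a_e$ is bounded, and $b_e=\av n_2^e\cdot\av(n_3^e\xi_3^e)$ is close to $\frac12$.

The functions $x_0,x_2^e,x_4^e$ are linearly independent. The function $f_e=\omega_e'/(b_e\av n_4^e)$ is dual to $x_4^e$. It is bounded, and the mean of $f_ex_4^e$ on each block is at least $\frac14$.

Next we perturb $\hat Q$, adding a very small multiple of a new sign to each of
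\[
\hat Qx_0,\qquad \hat Qx_1^e,\qquad \hat Qx_2^e,\qquad \hat Qx_3^e,
\]
in this order. Each addition is made by a term that is the product of the new sign and a dual function, and it leaves the earlier functions unchanged. The dual functions exist at every stage. The $x_1^e$ become independent at the first stage, because the $N_1^e$ are independent. The later functions are independent of the earlier ones because of their new signs.

Afterwards $w,\hat Qx_0,x_3^e$ are linearly independent on each row block, and $x_0,x_2^e,x_4^e$ are linearly independent on each column block. The dual functions $f_e$ change arbitrarily little. We have $\|\hat Q\|=O(1/G)$.

Take two orthogonal copies of this solution, one for each coordinate. Then every $2\times2$ matrix of inner products between two of the pairs constructed so far is a real multiple of the identity, on each block.

\textit{Step} 2: \textit{the junction.} Let each $x_5^e$ be a pair of new signs on the row side. Let each $y^m$ be a pair of new signs on the column side. Write $B_m=U\operatorname{diag}(\rho,\rho^{-1})V$ with $U,V$ unitary and $\rho=\|B_m\|$. Set
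\[
x_6^{m^+}=U\operatorname{diag}(1,\rho^{-1})\,y^m,\qquad x_6^{m^-}=V^{-1}\operatorname{diag}(\rho^{-1},1)\,y^m.
\]
Both are bounded, and $B_mx_6^{m^-}=x_6^{m^+}$.

Add to $\hat Q$ the operator that vanishes on the orthogonal complement of the $y^m$ and satisfies
\[
x_6^{m^+}\longmapsto\frac{B_mx_5^{m^-}-x_5^{m^+}}{N_7^m}.
\]
Its norm is $O(\max_m\|B_m\|/|G_7^m|)$, which is $o(1/G)$ by \eqref{dom}. Also add $SG^{-1}\sum_e x_5^e\otimes f_e$, coordinate by coordinate, where $S$ is a large constant. On the row side, $\hat Q$ acts by its adjoint. These terms do not affect the equations of Step 1.

Only the equations for $t=5$ and $t=6$ remain. Put
\[
\Delta_5=x_5^e-x_3^e,\quad g_5=G\hat Qx_4^e,\qquad\quad \Delta_6=x_6^e-x_4^e,\quad g_6=-G\hat Qx_5^e.
\]
These pairs are bounded on each block. On a block, the matrix of inner products of $g_5$ with $\Delta_5$ is $S+O(1)$ times the identity, with a real scalar. The matrix of inner products of $g_6$ with $\Delta_6$ is
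\[
\bigl(S\,\av(f_ex_4^e\mid\text{block})\pm G\,\av(1/N_7^m)\bigr)
\]
times the identity. For large $S$, both scalars are at least $1$.

\textit{Step} 3: \textit{operators in place of twisting numbers.} Work in the Hilbert space of one block, and regard $\Delta_t$ and $g_t$ as maps from a two-dimensional space. Let $\Pi$ be the orthogonal projection onto the image of $\Delta_t$. The operator
\[
H_t^e=g_t(g_t^*\Delta_t)^{-1}g_t^*+1-\Pi\qquad(t=5,6)
\]
is positive definite and satisfies $H_t^e\Delta_t=g_t$. It is the identity off a space of dimension at most four. By compactness, its spectrum lies in $[C^{-1},C]$ with $C$ depending only on $k$. Thus the remaining equations hold if we replace $G/|N_t^e|$ by $H_t^e$; recall that $N_5>0>N_6$.

\textit{Step} 4: \textit{dilation.} We return to scalars by a finite version of Naimark's dilation. Fix $t\in\{5,6\}$ and a block on the corresponding side. Let $h_e^+=M+o(1)$ and $h_e^-=M^{-1}+o(1)$ be the two values of $G/|N_t^e|$. The classes over the block correspond to the subsets $\mathcal J\subset\EE$ on which the larger value is taken. Define
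\[
W_{\mathcal J}=M^{-3}\ \ (|\mathcal J|\ge2),\qquad
W_{\{e\}}=\frac{H_t^e-h_e^-}{h_e^+-h_e^-}-\sum_{\mathcal J\ni e,\ |\mathcal J|\ge2}W_{\mathcal J},\qquad
W_\emptyset=1-\sum_{\mathcal J\ne\emptyset}W_{\mathcal J}.
\]
If $M$ is large in terms of $k$, all these operators are positive definite. They satisfy
\[
\sum_{\mathcal J}W_{\mathcal J}=1,\qquad \sum_{\mathcal J}\frac{G}{|N_t^e(\mathcal J)|}\,W_{\mathcal J}=H_t^e.
\]

Let $\Gamma_a$, for the class $a$ given by the block and $\mathcal J$, be the Gram matrix of the coordinates of $W_{\mathcal J}^{1/2}\phi$, or of $W_{\mathcal J}^{1/2}\phi'$. It is positive definite on $E_a$ by the independence in Steps 1 and 2. By the two identities above, both sides of \eqref{compat} equal the matrix of inner products of $\phi$ with $\hat Q\phi'$. So \eqref{compat} holds.

The map $f\mapsto(W_{\mathcal J}^{1/2}f)_{\mathcal J}$ is an isometry. It carries $\hat Q$ of each coordinate to the value required by $L$, except for the coordinates of the $x_4^e$ and $x_5^e$. For those, the discrepancy has norm $O(M/G)$, and they have bounded dual functions. Since $\|\hat Q\|=O(1/G)$, the stated bounds follow.
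\end{proof}

\section{Proof of Theorems A, B and C}

\begin{proof}[Proof of Theorem A]
Suppose first that the $A_m$ are dominant over $K$, and let $n$ be large. Make the choices of Section 4. Condition (a) of Proposition \ref{round} holds by construction, and (b) is Lemma \ref{lattice}. It remains to check (c).

Start with the solution of Proposition \ref{identity}. For each of the other infinite places, give every type of class $a$ a random component in $E_a$ at that place. Take this component to be an invertible linear image of independent variables uniform in $\{-1,0,1\}$, independently for different places. Choose the linear map so that the class has the moment given by Proposition \ref{other}.

At a complex place we use the combinations $y+\sqrt{-1}\,y'$ of two such variables. The complex bilinear moments then vanish, so the Hermitian form of \eqref{compat} implies the real one.

The resulting set of types is bounded in size, and the weights are bounded below. At each of the other places, Lemma \ref{kernel} gives a kernel of operator norm $O(1/G)$, and hence with entries $o(1)$. Add these kernels to the one from Proposition \ref{identity}.

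The new components have conditional mean zero, and formula \eqref{formula} is linear in them. So each kernel annihilates the components belonging to the other places. The sum is therefore a real solution, and its kernel is $G(1+O(\delta))\ge G/2$. It satisfies \eqref{e4}. It is rich, because the solution at the inclusion is rich and no nonzero polynomial of degree at most two vanishes on a grid $\{-1,0,1\}^d$.

Propositions \ref{round} and \ref{reduce} now give a translation surface $X$ with $A_1^n,\dots,A_k^n\in\SL(X)$. Conjugating the matrices only changes $X$ by a linear map. This proves sufficiency and the last assertion.

For necessity we use two known facts. Let $A\in\SL(X)$ have eigenvalues $\lambda^{\pm1}$ with $\lambda>1$.
\begin{itemize}
\item The field $K=\Q(\tr A)$ does not depend on $A$, and the periods of $X$ span a two-dimensional vector space over $K$ (\cite[Appendix]{KS}, \cite[\S9]{McM2}).
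\item On $H_1(X)$, an affine map with derivative $A$ has $\lambda$ as a simple eigenvalue, and all its other eigenvalues have smaller modulus \cite[Theorem 5.3]{McM1}.
\end{itemize}
Choose coordinates in which the periods span $K^2$. Then $\SL(X)\subset\SL_2(K)$, and this group preserves a lattice commensurable with $\OK^2$. So each of its elements has a power in $\SL_2(\OK)$.

The period map $H_1(X;\Q)\to K^2$ is surjective and equivariant. Hence the eigenvalues of every $\sigma(A)$ occur on $H_1(X)$. If $\sigma$ is not the inclusion, then $\sigma(\tr A)\ne\tr A$, so these eigenvalues differ from $\lambda^{\pm1}$. They therefore have modulus less than $\lambda$. Applying this to even powers of the $A_m$ completes the proof.
\end{proof}

\textbf{Brief summary.} One set of twists, with numbers $N_1^e$, turns a single surface towards all $2k$ eigenlines. This requires only simultaneous Diophantine approximation. Five more twists follow each eigenline, and one very long twist joins the two ends of each axis. At the inclusion, the twists $N_3$ and $N_4$ make the paths close up exactly. At the other embeddings, the opposite twists $N_5$ and $N_6$ do so, and dominance makes the necessary correction to the kernel small. The kernel stays large and positive, so it can be replaced by an intersection matrix.

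\begin{proof}[Proof of Theorem B]
A power of a bi-Perron unit has the same trace field as the unit, because powers of a dominant matrix are dominant. Necessity therefore follows from the first fact quoted above.

Conversely, suppose that every $\lambda_m$ has trace field $K$. The matrices
\[
\begin{bmatrix}\lambda_m+\lambda_m^{-1}&-1\\1&0\end{bmatrix}
\]
are dominant over $K$. Conjugate them by suitable elements of $\SL_2(\Z)$ so that their eigenlines are distinct. For large $n$, their $n$th powers lie in one Veech group by Theorem A, and they freely generate a free group by the ping-pong lemma.

Now let $K$ be any real number field. By Minkowski's theorem there is $t\in\OK$ with $t>3$ whose other conjugates have modulus less than $1$. The larger root of $x^2-tx+1$ is a bi-Perron unit with trace field $K$. Apply the first part to two copies of it.
\end{proof}

By \cite{HL}, the Veech groups in Theorem B contain no parabolic elements when $K$ is not totally real.

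\begin{proof}[Proof of Theorem C]
A Veech group with a hyperbolic element is conjugate into $\SL_2(K)$ for a number field $K$. So the eigenlines of its hyperbolic elements have algebraic cross-ratios.

Conversely, suppose that the cross-ratios are algebraic. After a linear change of coordinates, the given lines are defined over a real number field $K$. We may enlarge $K$ so that its degree $d$ is at least $3$. By Dirichlet's unit theorem there are arbitrarily large units $\lambda\in K$ whose other conjugates all have modulus within a bounded factor of $\lambda^{-1/(d-1)}$. For large $\lambda$, these conjugates lie in the annulus $\lambda^{-1}<|z|<1$.

Pair each given line with a further line defined over $K$, so that all the lines are distinct. Let $A_m\in\SL_2(K)$ act by $\lambda$ on the $m$th given line and by $\lambda^{-1}$ on its partner. It preserves a lattice commensurable with $\OK^2$, so some power lies in $\SL_2(\OK)$. That power is dominant over $K$, and Theorem A applies.
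\end{proof}

Our proof uses the passage to high powers in an essential way. This leaves the following question.

\begin{question}
Let $\Gamma\subset\SL_2(\OK)$ be a convex cocompact free group. Suppose that there is $\alpha<1$ such that, for every $\gamma\in\Gamma$ and every $\sigma$ other than the inclusion, the spectral radius of $\sigma(\gamma)$ is at most the $\alpha$th power of that of $\gamma$. Must a subgroup of finite index in $\Gamma$ lie in a Veech group?
\end{question}

\end{document}
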